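\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newcommand{\C}{{\mathbb C}}
\newcommand{\D}{{\mathbb D}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Rot}{{\mathcal R}}
\newcommand{\tef}{transcendental entire function}
\newcommand{\eps}{\varepsilon}
\newcommand{\ov}{\overline}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{lemma}{Lemma}[section]
\numberwithin{equation}{section}

\begin{document}

\title[Siegel discs and univalent Baker domains]{Siegel discs of entire functions and boundaries of univalent Baker domains}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{30D05, 37F10, 37F50}

\begin{abstract}
We prove a version of Runge's theorem which preserves conjugacy to a rotation, and use it to show that every irrational number is the rotation number of a Siegel disc of a {\tef}. We also construct a {\tef} with a bounded Siegel disc whose boundary is a pseudo-circle. This gives a univalent Baker domain whose boundary is connected but contains no arc.
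\end{abstract}

\maketitle

\section{Introduction}

Let $f$ be a {\tef}, with iterates $f^n$. The {\it Fatou set} $F(f)$ is the largest open set in which the iterates form a normal family, the {\it Julia set} $J(f)$ is its complement, and the {\it escaping set} $I(f)$ consists of the points whose orbits tend to $\infty$; see \cite{B93}.

This paper concerns the invariant components $U$ of $F(f)$ in which $f$ is univalent. Such a component is simply connected, and a conformal map $\phi$ of the unit disc $\D$ onto $U$ conjugates $f$ to a M\"obius map. If this map has no fixed point in $\D$, then $U\subset I(f)$ and $U$ is a {\it univalent Baker domain}. Otherwise $U$ is a {\it Siegel disc}, and we can choose $\phi$ so that
\begin{equation}\label{lin}
f(\phi(\zeta))=\phi(\lambda_\alpha\zeta),\quad\text{where }\lambda_\alpha=e^{2\pi i\alpha}.
\end{equation}
The irrational number $\alpha$ is called the {\it rotation number}. The two types are closely related: as in an example of Herman \cite{H85}, a Siegel disc about $0$ of $ze^{h(z)}$ lifts under the exponential map to a univalent Baker domain of $z+h(e^z)$.

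Univalent Baker domains were classified by Bara\'nski and Fagella \cite{BF01}. Rippon and Stallard \cite{RS18} showed that, however irregular the boundary of such a domain may be, the angular limits of $\phi$ lie in $I(f)$ outside a set of capacity zero, and they applied this to all Baker domains with connected boundary. This leads one to ask how irregular these boundaries can be and, more generally, what restrictions are placed on a conformal automorphism of a domain by the requirement that it extends to an entire function. For Siegel discs there are two classical questions of this kind.

The first is which rotation numbers occur. By work of Siegel \cite{S42} and Brjuno \cite{Br71}, every analytic germ $\lambda_\alpha z+O(z^2)$ is conjugate to a rotation if
\begin{equation}\label{brjuno}
\sum_{n}\frac{\log q_{n+1}}{q_n}<\infty,
\end{equation}
where $q_n$ are the denominators of the convergents of $\alpha$. Yoccoz \cite{Y95} proved that \eqref{brjuno} is necessary for $\lambda_\alpha z+z^2$ to have a Siegel disc about $0$, and Douady \cite{D87} conjectured that it is necessary for all rational maps of degree at least two. Necessity is known for further families of polynomials \cite{PM93,G19}, and for some {\tef}s, including $\lambda_\alpha ze^z$; see \cite{G01,O05}. We know of no earlier example of a non-linear entire function with a Siegel disc for which \eqref{brjuno} fails. Our first result shows that for entire functions there is no arithmetic restriction at all.

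\begin{theorem}\label{thm1}
For every irrational number $\alpha$ there is a {\tef} with a Siegel disc of rotation number $\alpha$.

More precisely, let $\phi_0:\D\to\C$ be any conformal map with $\phi_0(0)=0$. Then $\phi_0$ is a locally uniform limit of Riemann maps of Siegel discs about $0$, with rotation number $\alpha$, of {\tef}s of the form $ze^{h(z)}$.
\end{theorem}

The second question, raised for rational maps by Douady and Sullivan \cite{D83}, is whether the boundary of a Siegel disc is always a Jordan curve. When $\alpha$ is of bounded type this holds for all rational maps \cite{Zh11} and for a class of entire functions \cite{Za10}. An unbounded Siegel disc of an entire function is never a Jordan domain \cite{BW91}, so for entire functions the question concerns bounded Siegel discs. Ch\'eritat \cite{C11} constructed a relatively compact Siegel disc bounded by a {\it pseudo-circle}, a continuum which contains no arc (see Section~2). His map is injective and is defined only on a proper subdomain of $\C$. We show that the same can happen for an entire function.

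\begin{theorem}\label{thm2}
There is a {\tef} $f(z)=ze^{h(z)}$ with a bounded Siegel disc about $0$ whose boundary is a pseudo-circle and whose rotation number does not satisfy \eqref{brjuno}.
\end{theorem}

Lifting this example gives the following.

\begin{corollary}\label{cor1}
There is a {\tef} $g$ with an invariant univalent Baker domain $U$ such that $\partial U$ is connected, lies in $I(g)$, and contains no arc.
\end{corollary}

Our method gives no bound on the growth of these functions, and it says nothing about rational maps.

Runge's theorem has been used to construct wandering domains of very general shapes; see \cite{MRW}. The difficulty in using it here is that, when \eqref{brjuno} fails, an arbitrarily small error can destroy a Siegel disc. In Section~3 we show that the error can be cancelled by a Cauchy integral over any one arc of the boundary of an invariant disc. We then use quasiconformal surgery to move such an arc far away. By alternating these operations we push the singularities to $\infty$.

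For Theorem~\ref{thm2} we combine this with the method of Anosov and Katok \cite{AK70}, in which one passes repeatedly through rational rotation numbers. The use of such a scheme to produce an invariant pseudo-circle is due to Handel \cite{Ha82}, Herman \cite{H86} and Ch\'eritat \cite{C11}. The comparison of a perturbed rational rotation with a vector field is also a familiar tool in the study of Siegel discs; see \cite{BC12}.

\section{Background material}

We write $D_r=\{z:|z|<r\}$ and $\T=\partial\D$. A {\it conformal map} is an injective analytic function. We use Runge's theorem, Carath\'eodory's kernel theorem and the compactness of normalised families of conformal maps without further reference. We also need the measurable Riemann mapping theorem \cite[Chapter~V]{A06}.

\begin{theorem}\label{mrmt}
If $\mu$ is measurable in $\C$ and $\|\mu\|_\infty<1$, then there is a unique quasiconformal map $H:\C\to\C$ with complex dilatation $\mu$ which fixes $0$ and $1$. As $\|\mu\|_\infty\to0$, the maps $H$ and $H^{-1}$ tend locally uniformly to the identity.
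\end{theorem}

The next result is a quantitative form of Siegel's theorem.

\begin{theorem}\label{siegel}
Let $0<\rho_1<\rho_2$, and let $F_N(\xi)=\omega_N\xi+E_N(\xi)$ be analytic in $D_{\rho_2}$, where $|\omega_N|=1$ and $E_N(0)=E_N'(0)=0$. Suppose that $c_N>0$,
\[
|\omega_N^n-1|\ge c_N/n\ \text{ for }n\ge1,\quad\text{and}\quad \sup|E_N|/c_N\to0\ \text{ as }N\to\infty.
\]
Then, for large $N$, there are conformal maps $\Lambda_N:D_{\rho_1}\to D_{\rho_2}$, fixing $0$ and tending uniformly to the identity, such that $F_N(\Lambda_N(\xi))=\Lambda_N(\omega_N\xi)$.
\end{theorem}

This is what the usual iterative proof gives \cite[Section~II.6]{CG93}. We recall the step which shows the dependence on $c=c_N\le2$. If $|E|\le c\eta$ in $D_\rho$, then the solution $w=O(\xi^2)$ of $w(\omega\xi)-\omega w(\xi)=E(\xi)$ is $O(\eta\delta^{-2})$ in $D_{\rho-\delta}$. If $\eta\delta^{-3}$ is small, then conjugating by $\xi+w(\xi)$ gives a new error
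\[
E_1(\xi)=E(\xi+w(\xi))-E(\xi)+w(\omega\xi)-w(\omega\xi+E_1(\xi)),
\]
which is $O(c\eta^2\delta^{-3})$ in $D_{\rho-5\delta}$. Thus the recursion for $\eta$ does not involve $c$.

A continuum is {\it hereditarily indecomposable} if, whenever two of its subcontinua meet, one contains the other. In particular, it contains no arc. It is {\it circle-like} if, for each $\eps>0$, it has a continuous map onto $\T$ whose fibres have diameter less than $\eps$. A {\it pseudo-circle} is a hereditarily indecomposable circle-like continuum which separates the plane. Part~(a) below is due to Bing \cite{Bi51}, and part~(b) follows from the existence of order arcs \cite[Theorem~14.6]{IN99}.

\begin{theorem}\label{bing}
\begin{itemize}
\item[(a)] There is a pseudo-circle which has exactly two complementary domains and is the boundary of each of them.
\item[(b)] If $M$ is a non-degenerate continuum and $y\in M$, then $M$ is a limit, in the Hausdorff metric, of proper subcontinua which contain $y$.
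\end{itemize}
\end{theorem}

Finally, we need a result of Bergweiler \cite{B95}.

\begin{theorem}\label{lift}
If $h$ is a non-constant entire function, $f(z)=ze^{h(z)}$ and $g(z)=z+h(e^z)$, then $J(g)=\exp^{-1}(J(f))$.
\end{theorem}

\section{Two results on conformal rotations}

Let $\Omega$ be a domain containing $0$ and let $\alpha$ be real. We call $(f,\phi)$ a {\it rotation pair} in $\Omega$, with rotation number $\alpha$, if
\begin{itemize}
\item $f$ is analytic in $\Omega$ and its only zero is a simple zero at $0$;
\item $\phi$ is a conformal map of some disc $D_\rho$ into $\Omega$, with $\phi(0)=0$, and \eqref{lin} holds in $D_\rho$.
\end{itemize}
We call the pair an {\it $R$-model} if, in addition,
\[
\ov{D_R}\subset\Omega\quad\text{and}\quad\sup|\phi|>R.
\]
An estimate for a function on a set will include the assertion that the function is defined there.

Our first result is the version of Runge's theorem mentioned in the abstract.

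\begin{theorem}\label{extend}
Let $(f_0,\phi_0)$ be a rotation pair in a simply connected domain $\Omega$, with irrational rotation number $\alpha$, and suppose that $\sup|\phi_0|>R$. Let $\ov{D_s}$ lie in the domain of $\phi_0$, let $K\subset\Omega\cap\ov{D_R}$ be compact, and let $\eps>0$. Then, for every real $\beta$ sufficiently close to $\alpha$, there is an $R$-model $(f,\phi)$ with rotation number $\beta$ such that
\[
|f-f_0|<\eps\ \text{ on }K\quad\text{and}\quad|\phi-\phi_0|<\eps\ \text{ on }\ov{D_s}.
\]
Moreover, if $D_\rho$ is the domain of $\phi$, then
\begin{equation}\label{gate}
\phi\text{ is continuous on }\ov{D_\rho}\quad\text{and}\quad\sup_{j\in\Z}|\phi(\lambda_\beta^j\zeta)|>R\ \text{ for }|\zeta|=\rho.
\end{equation}
\end{theorem}

We work in the Banach algebra $W$ of functions $\sigma(t)=\sum_{n\in\Z}c_nt^n$ on $\T$ with
\[
\|\sigma\|=\sum_{n\in\Z}(1+|n|)|c_n|<\infty,
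\]
which contains all smooth functions. Let $W^+$ be the subalgebra in which $c_n=0$ for $n<0$. We regard its elements as functions on $\ov\D$. The rotations $\Rot_\beta\sigma(t)=\sigma(\lambda_\beta t)$ are isometries of $W$, and they commute with the projection $P:W\to W^+$, of norm one, given by
\[
P\sigma(\zeta)=\frac1{2\pi i}\int_\T\frac{\sigma(t)}{t-\zeta}\,dt,\quad\zeta\in\D.
\]

\begin{lemma}\label{cauchy}
Let $\phi_0$ be conformal in a neighbourhood of $\ov\D$. Then every $\phi\in W^+$ close to $\phi_0$ is injective on $\ov\D$, and
\[
C_\phi\sigma(\zeta)=\frac1{2\pi i}\int_\T\frac{\sigma(t)\phi'(t)}{\phi(t)-\phi(\zeta)}\,dt,\quad\zeta\in\D,
\]
defines a bounded operator $C_\phi:W\to W^+$ which depends analytically on $\phi$.
\end{lemma}

\begin{proof}
The function $Q_\phi(t,\zeta)=(\phi(t)-\phi(\zeta))/(t-\zeta)$ has norm at most $\|\phi\|$ in the Banach algebra of absolutely convergent power series in two variables. Now $Q_{\phi_0}$ is invertible in this algebra, since $1/Q_{\phi_0}$ is analytic near $\ov\D\times\ov\D$. Hence, for $\phi$ near $\phi_0$, the inverse $1/Q_\phi=\sum d_{jl}t^j\zeta^l$ exists and depends analytically on $\phi$. In particular, $\phi$ is injective. On differentiating and then integrating by parts, we obtain
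\[
(C_\phi\sigma)'(\zeta)=\frac{\phi'(\zeta)}{2\pi i}\int_\T\frac{\sigma'(t)\,dt}{\phi(t)-\phi(\zeta)}
=\phi'(\zeta)\sum_{j,l\ge0}d_{jl}\,\zeta^lP(t^j\sigma')(\zeta).
\]
The right-hand side is a bounded trilinear function of $\phi$, $1/Q_\phi$ and $\sigma$, with values in the space of absolutely convergent power series. Also, $\sigma\mapsto C_\phi\sigma(0)$ is a bounded functional which depends analytically on $\phi$. The result follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{extend}]
By restricting $\phi_0$ to a slightly smaller disc and rescaling, we can assume that $\phi_0$ maps a neighbourhood of $\ov\D$ conformally into $\Omega$, that $s<1$, and that $|\phi_0|>R$ on a non-degenerate closed arc $I\subsetneq\T$. Let $W_I$ be the closed subspace of $W$ consisting of the functions supported in $I$.

Since $\Omega$ is simply connected, we can write $f_0(z)=ze^{h_0(z)}$, with $h_0(0)=2\pi i\alpha$, and $\phi_0(\zeta)=\zeta e^{u_0(\zeta)}$. Then \eqref{lin} becomes
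\begin{equation}\label{loglin}
h_0\circ\phi_0=\Rot_\alpha u_0-u_0+2\pi i\alpha.
\end{equation}
The functions $a=\zeta\phi_0'/\phi_0$ and $b=\Rot_\alpha a$ are analytic and non-zero near $\ov\D$. Differentiating \eqref{loglin} gives
\begin{equation}\label{deriv}
(h_0'\circ\phi_0)\,\phi_0\,a=b-a.
\end{equation}

We first consider a linear problem. For $v\in W^+$, $\sigma\in W_I$ and a polynomial $k$, put
\[
T_\beta(v,\sigma,k)=b\,(\Rot_\beta v-v)-C_{\phi_0}\sigma-k\circ\phi_0.
\]
We claim that there are a finite-dimensional normed space $E$ of polynomials and a constant $M$ such that, for all $\beta$ near $\alpha$ and all $y\in W^+$, some $x$ in $X=W^+\times W_I\times E$ satisfies
\begin{equation}\label{approx}
\|x\|\le M\|y\|\quad\text{and}\quad\|T_\beta x-y\|\le\tfrac14\|y\|.
\end{equation}

Since $\alpha$ is irrational, there is a finite smooth partition of unity $\chi_0,\dots,\chi_n$ on $\T$ with $\chi_j$ supported in the interior of $\lambda_\alpha^jI$. For all $\beta$ near $\alpha$ we then have
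\begin{equation}\label{cover}
\operatorname{supp}\chi_j\subset\lambda_\beta^jI,\quad\text{for }0\le j\le n.
\end{equation}
Suppose that $\|y\|=1$, and put $y_j=\chi_jy/b$,
\[
\sigma_1=\sum_{j=0}^n\Rot_\beta^jy_j\in W_I\quad\text{and}\quad v_1=-\sum_{j=0}^n\ \sum_{0\le l<j}\Rot_\beta^ly_j.
\]
The norms of $\sigma_1$ and $v_1$ are bounded independently of $y$ and $\beta$, and
\[
y/b=\Rot_\beta v_1-v_1+\sigma_1.
\]
Applying $P$ and writing $v=Pv_1$, we obtain $y=b(\Rot_\beta v-v)+bP\sigma_1$. Hence
\[
T_\beta(v,-b\sigma_1,k)-y=L\sigma_1-k\circ\phi_0,
\]
where
\[
L\sigma_1(\zeta)=\frac1{2\pi i}\int_\T\left(\frac{b(t)\phi_0'(t)}{\phi_0(t)-\phi_0(\zeta)}-\frac{b(\zeta)}{t-\zeta}\right)\sigma_1(t)\,dt.
\]
The poles at $t=\zeta$ cancel, so this kernel is analytic near $\ov\D\times\ov\D$. Thus $L\sigma_1$ lies in a compact subset of $W^+$ which is independent of $y$ and $\beta$. By Runge's theorem, the polynomials in $\phi_0$ are dense in $W^+$. We can therefore achieve $\|L\sigma_1-k\circ\phi_0\|\le\frac14$ with $k$ chosen from a fixed finite set. Taking $E$ to be the span of this set proves \eqref{approx}.

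We now turn to the non-linear problem. Let $K'\subset\Omega$ be a compact neighbourhood of $K\cup\phi_0(\ov\D)$. By Runge's theorem there are polynomials $p$ arbitrarily close to $h_0$ on $K'$. For small $x=(v,\sigma,k)\in X$, put $u=u_0+av$, $\phi=\zeta e^u$ and
\[
G(x)=\Rot_\beta u-u+2\pi i\beta-(p+k)\circ\phi-C_\phi\sigma.
\]
We seek a zero of $G$. Apart from a term independent of $x$, the difference $G(x)-T_\beta x$ equals
\begin{equation}\label{rem}
(\Rot_\beta a-b)\Rot_\beta v-(p-h_0)\circ\phi-N(x),
\end{equation}
where
\[
N(x)=h_0\circ\phi-(b-a)v+(k\circ\phi-k\circ\phi_0)+(C_\phi-C_{\phi_0})\sigma.
\]
Compositions with $\phi$ can be expressed by Cauchy's formula as integrals of $(z-\phi)^{-1}\in W^+$ over a fixed curve in $K'$ surrounding $\phi_0(\ov\D)$. Together with Lemma~\ref{cauchy}, this shows that $N$ is analytic near $0$. It does not depend on $p$ or $\beta$, and its derivative at $0$ vanishes, by \eqref{deriv}. So we can fix a closed ball $B$ about $0$ in $X$ on which $N$ has Lipschitz constant at most $1/(8M)$.

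As $\beta\to\alpha$ and $p\to h_0$ on $K'$, the Lipschitz constants on $B$ of the first two terms of \eqref{rem} tend to $0$. So does $\|G(0)\|$, by \eqref{loglin}. We can therefore assume that $G-T_\beta$ has Lipschitz constant at most $1/(4M)$ on $B$, and that $2M\|G(0)\|$ is less than the radius of $B$.

Put $x_0=0$ and $x_{l+1}=x_l-x_l'$, where $x_l'$ is given by \eqref{approx} with $y=G(x_l)$. By induction, $x_l\in B$ and
\[
\|G(x_{l+1})\|\le\|G(x_l)-T_\beta x_l'\|+\frac{\|x_l'\|}{4M}\le\tfrac12\|G(x_l)\|.
\]
Hence $x_l$ converges to a zero $x=(v,\sigma,k)$ of $G$ with $\|x\|\le2M\|G(0)\|$.

For this solution, define $f(z)=ze^{h(z)}$, where
\[
h(z)=p(z)+k(z)+\frac1{2\pi i}\int_I\frac{\sigma(t)\phi'(t)}{\phi(t)-z}\,dt,\quad z\in\C\setminus\phi(I).
\]
Since $\|x\|$ is as small as we please, $\phi$ is injective on $\ov\D$ and close to $\phi_0$ there, and $\phi(I)$ stays a definite distance from $\ov{D_R}$. So the domain of $f$ contains $\ov{D_R}\cup\phi(\D)$. Also $h-p$ is small on $\ov{D_R}$, so $f$ is close to $f_0$ on $K$. The equation $G(x)=0$ says that $h\circ\phi=\Rot_\beta u-u+2\pi i\beta$ in $\D$, and hence $f(\phi(\zeta))=\phi(\lambda_\beta\zeta)$. Finally, the arcs $\lambda_\beta^jI$ cover $\T$, by \eqref{cover}, and this gives \eqref{gate}.
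\end{proof}

Theorem~\ref{extend} extends $f$ only as far as the invariant disc reaches. Our second result makes it reach further.

\begin{theorem}\label{stretch}
Let $(f,\phi)$ be an $R$-model with irrational rotation number $\alpha$, and suppose that $\phi(\ov{D_s})\subset\ov{D_R}$. Let $R'>R$ and $\eps>0$. Then there is a rotation pair $(g,\psi)$, with rotation number $\alpha$, in a simply connected domain containing $\ov{D_R}$, such that
\[
\sup|\psi|>R',\qquad|g-f|<\eps\ \text{ on }\ov{D_R},\qquad|\psi-\phi|<\eps\ \text{ on }\ov{D_s}.
\]
\end{theorem}

\begin{proof}
The idea is to attach thin fingers to the invariant disc along a finite piece of a backward orbit.

Choose $R_1$ with $R<R_1<\sup|\phi|$ such that $f$ is analytic near $\ov{D_{R_1}}$. After rescaling and rotating the variable $\zeta$, we can assume that $\phi$ is conformal near $\ov\D$ and that $\max_{\ov\D}|\phi|=|\phi(1)|=R_1$. Then $s<1$. Put $U=\phi(\D)$, $\lambda=\lambda_\alpha$ and $\zeta_j=\lambda^{-j}$.

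By Schwarz's lemma, the radial derivative of $|\phi|$ is positive at the points of $\ov\D$ where $|\phi|=R_1$. So, for all $r\in(R,R_1)$ close enough to $R_1$, it is positive at the points of $\ov\D$ where $|\phi|\ge r$. For such $r$ the set $\D\cap\phi^{-1}(D_r)$ is starlike, and hence
\begin{equation}\label{conn}
U\cap D_r\text{ is connected.}
\end{equation}
Take such an $r$, different from all the numbers $|\phi(\zeta_j)|$. The points $\zeta_j$ accumulate at $1$, so there is a least $m\ge1$ with $|\phi(\zeta_m)|>r$. Neither \eqref{conn} nor the value of $m$ is affected by small changes of $r$.

Let $S$ be the countable set formed by the critical values of $f|_{\ov{D_{R_1}}}$ and their forward images under this restriction. We construct smooth regular arcs $\gamma_j:[0,1]\to\C$, for $0\le j<m$, changing $r$ slightly if necessary, such that:
\begin{itemize}
\item[(i)] $\gamma_j(t)=\phi(\zeta_je^t)$ for small $t$, and $\gamma_j(t)\notin\ov U\cup S$ for $t>0$;
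\item[(ii)] the arcs are simple and disjoint, $|\gamma_0|\ge R_1$, and $|\gamma_0(1)|>R'$;
\item[(iii)] for $j\ge1$, either $\gamma_j$ lies in $D_r$, or it meets $\partial D_r$ exactly once, transversally and at an interior point;
\item[(iv)] for $j\ge1$, we have $f\circ\gamma_j=\gamma_{j-1}$ near $\gamma_j^{-1}(\ov{D_r})$.
\end{itemize}
The arc $\gamma_0$ exists because $|\phi(e^t)|>R_1$ for small $t>0$ and $S$ is countable. Given $\gamma_0,\dots,\gamma_{j-1}$, lift $\gamma_{j-1}$ under $f$, starting from $\phi(\zeta_j)\in D_r$. By (i), the lift can be continued as long as it stays in $D_{R_1}$. It is simple, and it avoids $\ov U\cup S$ for $t>0$, by the forward invariance of $\ov U$ and $S$. By Sard's theorem, a small change of $r$ makes the lift transverse to $\partial D_r$, with no endpoint on this circle. Such a change preserves the properties of the earlier arcs.

A point of the lift in $\ov{D_r}$ cannot lie on $\gamma_0$. Nor can it lie on $\gamma_l$ with $1\le l<j$, since its image would then lie on both $\gamma_{l-1}$ and $\gamma_{j-1}$. If the lift stays in $D_r$, we take it as $\gamma_j$. Otherwise we follow it until just after it first crosses $\partial D_r$. We then use the rest of $[0,1]$ to parametrise a smooth continuation outside $\ov{D_r}$, which avoids $S$ and is so short that it avoids $\ov U$ and the earlier arcs. This gives (i)--(iv).

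Next we extend each $\gamma_j$, in turn, to a smooth map $\Theta_j$ of a neighbourhood of $[0,1]$ in $\C$, with $\bar\partial\Theta_j=0$ on $[0,1]$. Near $0$ we put $\Theta_j(w)=\phi(\zeta_je^w)$. For $j\ge1$ we continue this near $\gamma_j^{-1}(\ov{D_r})$ as the lift of $\Theta_{j-1}$ under $f$. Along the rest of $[0,1]$ we use $\gamma_j(x)+iy\gamma_j'(x)$, where $w=x+iy$ and $\gamma_j$ is extended smoothly beyond $1$. These definitions agree to first order along the real axis where they overlap, so they can be patched by a cut-off function of $x$.

Let $\kappa>0$ be small. If $\delta>0$ is small enough, then the following hold on the rectangle $Q=[-\delta,1+\delta]\times[-\delta,\delta]$:
\begin{itemize}
\item[(a)] the maps $\Theta_j$ are embeddings with disjoint images, and $|\bar\partial\Theta_j|\le\kappa|\partial\Theta_j|$;
\item[(b)] $\Theta_j(w)=\phi(\zeta_je^w)$ if $\Re w\le0$, and $\Theta_j(w)\notin\ov U$ if $\Re w>0$;
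\item[(c)] $|\Theta_0|>r$, and $|\phi(\zeta_me^w)|>r$ if $|w|\le\delta$;
\item[(d)] if $j\ge1$ and $\Theta_j(w)\in D_r$, then $f(\Theta_j(w))=\Theta_{j-1}(w)$, and $\Theta_j$ maps the horizontal segment from $w$ to the left side of $Q$ into $D_r$.
\end{itemize}

We now define a standard finger. Let $\chi:\C\to[0,1]$ be smooth, equal to $1$ in $D_{\delta/4}$ and supported in $D_{\delta/2}$. For small $\eta>0$, put
\[
\tau(w)=w+\eta\chi(w)\log\frac1{e^{-1/\eta}-w},\quad\text{for }\Re w\le0.
\]
Where $|w|<\delta/4$, the map $\tau$ is analytic and $\Re\tau'\ge1$. Elsewhere its differential tends uniformly to the identity as $\eta\to0$. So, for small $\eta$,
\[
|\bar\partial\tau|\le\kappa|\partial\tau|\quad\text{and}\quad\Re\frac{\tau(w)-\tau(w')}{w-w'}\ge\frac12\ \text{ for }w\ne w'.
\]
Also $\tau(0)=1$, and $\tau(w)-w$ has real part in $[0,1]$ and imaginary part of modulus at most $\pi\eta/2$. It follows that $\tau$ is a diffeomorphism of the left half-plane onto a domain $\{x+iy:x<\ell(y)\}$, where $0\le\ell\le1$, $\ell(0)=1$ and $\ell(y)=0$ for $|y|\ge\delta$.

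Put $B_j=\{\zeta_je^w:|w|<\delta,\ \Re w<0\}$. Define $\phi_1$ on $\D$ by
\[
\phi_1(\zeta_je^w)=\Theta_j(\tau(w))\ \text{ in }B_j,\quad\text{for }0\le j<m,
\]
and $\phi_1=\phi$ elsewhere. By (a) and (b), $\phi_1$ is a quasiconformal map, with complex dilatation of modulus at most $2\kappa$, of $\D$ onto
\[
U_1=U\cup\bigcup_{j=0}^{m-1}\Theta_j(\{x+iy:0\le x<\ell(y)\}).
\]
We have $\gamma_0(1)\in\partial U_1$, and $\phi_1=\phi$ on $\ov{D_s}$ if $\delta$ is small. By (c) and (d), each point of $U_1\cap D_r$ can be joined within this set to $U\cap D_r$. So $U_1\cap D_r$ is connected, by \eqref{conn}, and therefore $\Omega_1=D_r\cup U_1$ is simply connected.

We claim that
\begin{equation}\label{compat}
f(\phi_1(\zeta))=\phi_1(\lambda\zeta)\quad\text{whenever }\phi_1(\zeta)\in D_r.
\end{equation}
If $\zeta\in B_j$ with $1\le j<m$, this follows from (d). Otherwise, by (c), $\zeta$ lies in none of $B_0,\dots,B_m$. Then $\phi_1=\phi$ at both $\zeta$ and $\lambda\zeta$, and \eqref{compat} follows from \eqref{lin}.

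By \eqref{compat}, we can define a quasiregular map $f_1$ on $\Omega_1$ by putting $f_1=f$ in $D_r$ and $f_1=\phi_1\circ(\lambda\phi_1^{-1})$ in $U_1$. It vanishes only at $0$. In $U_1$ let $\mu$ be the complex dilatation of $\phi_1^{-1}$, which is invariant under $f_1$. Extend $\mu$ by pulling back to all points whose orbits under $f_1$ reach $U_1$, and put $\mu=0$ in the rest of $\C$. Until an orbit reaches $U_1$ it moves by the analytic map $f$. So $\|\mu\|_\infty\le2\kappa$, and $\mu$ is invariant under $f_1$ throughout $\Omega_1$.

Let $H$ be given by Theorem~\ref{mrmt}. Then $g=H\circ f_1\circ H^{-1}$ and $\psi=H\circ\phi_1$ form a rotation pair in $H(\Omega_1)$, with rotation number $\alpha$. Since $r>R$ and $\gamma_0$ do not depend on $\kappa$, the required estimates hold when $\kappa$ is small enough.
\end{proof}

Applying Theorem~\ref{stretch}, and then Theorem~\ref{extend} with $R'$ in place of $R$ and $K=\ov{D_R}$, we obtain the following.

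\begin{corollary}\label{step}
Let $(f,\phi)$ be an $R$-model with irrational rotation number $\alpha$, and suppose that $\phi(\ov{D_s})\subset\ov{D_R}$. Let $R'>R$ and $\eps>0$. Then, for every real $\beta$ sufficiently close to $\alpha$, there is an $R'$-model $(g,\psi)$ with rotation number $\beta$ such that
\[
|g-f|<\eps\ \text{ on }\ov{D_R}\quad\text{and}\quad|\psi-\phi|<\eps\ \text{ on }\ov{D_s},
\]
and \eqref{gate} holds for $\psi$ and $R'$.
\end{corollary}

\section{Proof of Theorem~\ref{thm1}}

For $0<t<1$, the function $\phi_0(t\zeta)+\eta\sum_{n\ge2}\zeta^n/n^3$ is conformal in $\D$ if $\eta>0$ is small. So we can assume that the Taylor series of $\phi_0$ has radius of convergence exactly $1$.

Let $0<s<1$, and choose $R_1$ and a small $\eps>0$ such that
\[
\max_{\ov{D_s}}|\phi_0|+\eps<R_1<\sup_\D|\phi_0|.
\]
Put $R_n=R_1+n-1$. Apply Theorem~\ref{extend}, with $\beta=\alpha$, to $f_0=\phi_0\circ(\lambda_\alpha\phi_0^{-1})$ in $\Omega=\phi_0(\D)$. This gives an $R_1$-model $(f_1,\phi_1)$ with $|\phi_1-\phi_0|<\eps/2$ on $\ov{D_s}$. Repeated use of Corollary~\ref{step}, always with $\beta=\alpha$, now gives $R_n$-models $(f_n,\phi_n)$ with rotation number $\alpha$ such that
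\[
|f_{n+1}-f_n|<2^{-n}\ \text{ on }\ov{D_{R_n}}\quad\text{and}\quad|\phi_{n+1}-\phi_n|<2^{-n-1}\eps\ \text{ on }\ov{D_s}.
\]
The corollary applies at every stage because $\phi_n(\ov{D_s})\subset D_{R_1}$.

Thus $f_n$ converges locally uniformly to an entire function $f$ with $f'(0)=\lambda_\alpha$. By Hurwitz's theorem, $f(z)=ze^{h(z)}$ with $h$ entire. Also $\phi_n$ converges in $D_s$ to a function $\phi$ with $|\phi-\phi_0|\le\eps$. For small $\eps$ this limit is non-constant, and hence conformal, and it satisfies \eqref{lin}.

If $h$ is not constant, then $f$ is transcendental and has a Siegel disc about $0$ with rotation number $\alpha$. In this case $\phi$ extends to a conformal map of some disc $D_\rho$, with $\rho\ge s$, onto the Siegel disc. If $h$ is constant, then $\phi$ is linear, and we put $\rho=\infty$.

Now carry out this construction for sequences $s\to1$ and $\eps\to0$. If $\rho\ge\rho_0>1$ along a subsequence, then the corresponding maps $\phi$ form a normal family in $D_{\rho_0}$, and so $\phi_0$ extends analytically to $D_{\rho_0}$. This is impossible, so $\rho\to1$. Hence the functions $f$ are eventually transcendental, and the Riemann maps $\zeta\mapsto\phi(\rho\zeta)$ of their Siegel discs converge to $\phi_0$. This proves Theorem~\ref{thm1}.

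\section{Proofs of Theorem~\ref{thm2} and Corollary~\ref{cor1}}

We need two lemmas. The first is a known property of finite covers of the pseudo-circle (compare \cite{BL92}), and we include a proof for completeness.

\begin{lemma}\label{sym}
Let $q\ge1$ be an integer and let $0<s_1<s_2$. There is a simply connected domain $G$ containing $0$, invariant under multiplication by $e^{2\pi i/q}$, whose boundary is a hereditarily indecomposable continuum in $\{s_1<|\zeta|<s_2\}$.
\end{lemma}

\begin{proof}
By applying a homeomorphism of the plane, we can place the pseudo-circle $\Sigma$ of Theorem~\ref{bing}, part~(a), in $\{s_1^q<|\zeta|<s_2^q\}$, with $0$ in its bounded complementary domain $G_0$. Let $\pi(\zeta)=\zeta^q$ and $G=\pi^{-1}(G_0)$. Then $G$ is bounded and simply connected, so $\partial G=\pi^{-1}(\Sigma)$ is a continuum.

Call a subcontinuum $L$ of $\partial G$ {\it small} if $\pi(L)\ne\Sigma$, and {\it large} otherwise. A proper subcontinuum of $\Sigma$ does not separate the plane, so its preimage consists of $q$ disjoint homeomorphic copies of it. Hence a small continuum $L$ is a component of $\pi^{-1}(\pi(L))$. If two small continua meet, then their images are nested, and so they are themselves nested. It remains to show that $\partial G$ is the only large continuum.

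By Zorn's lemma, each large continuum contains a minimal large continuum $M$. Let $y\in M$. By Theorem~\ref{bing}, part~(b), $M$ is a limit of small continua $M_n\subset M$ containing $y$. A small continuum containing $y$ cannot contain all the $M_n$, so it lies in one of them. Thus $M$ is the closure of the union of all the small continua containing $y$. It follows that two minimal large continua are equal or disjoint. The $q$ rotations of $M$ cover the connected set $\partial G$, so $M=\partial G$.
\end{proof}

The second lemma shows that, near a rational rotation number, we can change the shape of an invariant curve while the invariant disc still leaves $\ov{D_R}$.

\begin{lemma}\label{perturb}
Let $(f,\phi)$ be an $R$-model with rational rotation number $\beta$, which satisfies \eqref{gate}. Let $G$ be a simply connected domain with $0\in G$, $\ov G\subset D_\rho$ and $\lambda_\beta G=G$, and let $\eps>0$. Then there is an $R$-model $(g,\psi)$ with irrational rotation number $\alpha$ such that
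\[
|\alpha-\beta|<\eps,\qquad|g-f|<\eps\ \text{ on }\ov{D_R},
\]
and some curve $\psi(\partial D_s)$ is within Hausdorff distance $\eps$ of $\phi(\partial G)$.
\end{lemma}

\begin{proof}
We can assume that $\rho=1$. Let $q$ be the denominator of $\beta$ and put $\lambda=\lambda_\beta$. Let $\theta_0$ map a disc $D_{s_0}$ conformally onto $G$, with $\theta_0(0)=0$ and $\theta_0'(0)=1$. Choose $s<s_0$ so that $\phi(\theta_0(\partial D_s))$ is within Hausdorff distance $\eps/3$ of $\phi(\partial G)$. Define $Y_0$ in $G$ by $Y_0(\theta_0(\xi))=\xi\theta_0'(\xi)$. Both $\theta_0$ and $Y_0$ commute with multiplication by $\lambda$.

For a polynomial $k$ with $k(0)=1$, and real $t$, put $f_t=fe^{2\pi itk}$. As $t\to0$ we have, locally uniformly in $\D$,
\[
\phi^{-1}\circ f_t\circ\phi(\zeta)=\lambda(\zeta+2\pi itX(\zeta))+O(t^2),\quad\text{where }X(\zeta)=k(\phi(\zeta))\frac{\phi(\lambda\zeta)}{\lambda\phi'(\lambda\zeta)}.
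\]
The average
\[
Y(\zeta)=\frac1q\sum_{j=0}^{q-1}\lambda^{-j}X(\lambda^j\zeta)=\zeta+O(\zeta^2)
\]
is analytic in $\D$. Define $\theta$ near $0$ by
\begin{equation}\label{theta}
\theta^{-1}(\zeta)=\zeta\exp\int_0^\zeta\left(\frac1{Y(z)}-\frac1z\right)dz,\quad\text{so that}\quad Y(\theta(\xi))=\xi\theta'(\xi).
\end{equation}
Both $Y$ and $\theta$ commute with multiplication by $\lambda$.

By Runge's theorem in $\phi(G)$, we can choose $k$ so that $X$, and hence $Y$, is arbitrarily close to $Y_0$ on any given compact subset of $G$. Formula \eqref{theta} also holds for $\theta_0$ and $Y_0$. So we can fix $k$ such that $\theta$ maps a neighbourhood of $\ov{D_s}$ conformally into $G$, and $|\phi\circ\theta-\phi\circ\theta_0|<\eps/3$ on $\ov{D_s}$.

Let $D_{s_*}$ be the largest disc on which $\theta$ extends to a conformal map into $\D$. Then $s<s_*\le1$, by Schwarz's lemma. We claim that $\sup|\theta|=1$. If not, then for small $\eta>0$ the time-$\eta$ map $\Phi$ of the differential equation $\dot\zeta=Y(\zeta)$ takes $\theta(D_{s_*})$ conformally into $\D$. By \eqref{theta}, the map $\xi\mapsto\Phi(\theta(e^{-\eta}\xi))$ then extends $\theta$ to a larger disc, which is a contradiction. So the closure of $\theta(D_{s_*})$ contains a point of $\T$, together with its whole orbit under multiplication by $\lambda$. By \eqref{gate}, there is therefore $\rho_1\in(s,s_*)$ such that
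\begin{equation}\label{reach}
\sup_{D_{\rho_1}}|\phi\circ\theta|>R.
\end{equation}

The Taylor series of $X-Y$ contains no terms $\zeta^n$ with $n\equiv1\pmod q$. So we can solve
\[
\lambda^{-1}V(\lambda\zeta)-V(\zeta)=X(\zeta)-Y(\zeta)
\]
term by term, with $V=O(\zeta^2)$ analytic in $\D$. Put $S_t(\zeta)=\zeta+2\pi itV(\zeta)$. Then
\[
S_t^{-1}\circ\phi^{-1}\circ f_t\circ\phi\circ S_t(\zeta)=\lambda(\zeta+2\pi itY(\zeta))+O(t^2).
\]
Fix $\rho_2\in(\rho_1,s_*)$ and put $\psi_t=\phi\circ S_t\circ\theta$. By \eqref{theta},
\[
\psi_t^{-1}\circ f_t\circ\psi_t(\xi)=\lambda_{\beta+t}\,\xi+O(t^2),\quad\text{uniformly in }D_{\rho_2}.
\]
This map fixes $0$, and its derivative there is exactly $\lambda_{\beta+t}$.

Now take $t=\sqrt2/N$, where $N$ is a large integer. For $n\ge1$, the distance from $nq\sqrt2$ to $\Z$ is at least $1/(4nq)$. Hence the distance from $n(\beta+t)$ to $\Z$ is at least $1/(4q^2Nn)$, and
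\[
|\lambda_{\beta+t}^n-1|\ge\frac1{q^2Nn}.
\]
Since $Nt^2\to0$, Theorem~\ref{siegel} applies and gives maps $\Lambda_N$ on $D_{\rho_1}$. Put $g=f_t$ and $\psi=\psi_t\circ\Lambda_N$. Then $(g,\psi)$ is a rotation pair with rotation number $\beta+t$. As $N\to\infty$, we have $g\to f$ on $\ov{D_R}$ and $\psi\to\phi\circ\theta$ on $D_{\rho_1}$. By \eqref{reach}, this pair has the required properties for large $N$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm2}]
Let $\mathcal F_n$ be the set of plane continua which contain two intersecting subcontinua, each having a point at distance at least $1/n$ from the other. Each $\mathcal F_n$ is closed in the Hausdorff metric, and a continuum is hereditarily indecomposable if and only if it belongs to no $\mathcal F_n$.

Put $R_n=n+\frac14$. We construct $R_n$-models $(f_n,\phi_n)$, with irrational rotation numbers $\alpha_n$, and closed annuli
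\[
A_n=\phi_n(\{s_n^-\le|\zeta|\le s_n^+\}).
\]
The images in $A_n$ of the radial segments will be called its {\it fibres}. To begin, take any irrational $\alpha_0$, let $\phi_0(\zeta)=\zeta/(1-\zeta)$ in $\D$, and let $f_0=\phi_0\circ(\lambda_{\alpha_0}\phi_0^{-1})$ in $\{\Re z>-\frac12\}$. Note that $f_0''(0)\ne0$. Choose $A_0\subset D_{R_0}$.

Suppose that stage $n-1$ is complete, with $A_{n-1}\subset A_0$. Apply Corollary~\ref{step} with $s=s_{n-1}^+$, $R'=R_n$ and a rational number $\beta_n$ close to $\alpha_{n-1}$, whose denominator $d_n$ exceeds $n$. We obtain an $R_n$-model $(\tilde f,\tilde\phi)$ satisfying \eqref{gate}. If the approximation is close enough, then $\tilde\phi$ maps some annulus $\{s_1<|\zeta|<s_2\}$ into the interior of $A_{n-1}$. Let $G$ be given by Lemma~\ref{sym}, with $q=d_n$. Then $\tilde\phi(\partial G)$ is hereditarily indecomposable, and so is not in $\mathcal F_n$.

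Lemma~\ref{perturb} now gives an $R_n$-model $(f_n,\phi_n)$, with irrational rotation number $\alpha_n$, and a curve $\Gamma_n=\phi_n(\partial D_{t_n})$ which lies in the interior of $A_{n-1}$ and is not in $\mathcal F_n$. Choose $s_n^-<t_n<s_n^+$ so close together that
\begin{itemize}
\item $A_n$ lies in the interior of $A_{n-1}$;
\item the fibres of $A_n$ have diameter less than $1/n$;
\item no continuum in $A_n$ which meets every fibre belongs to $\mathcal F_n$.
\end{itemize}
The last condition can be met because such continua are close to $\Gamma_n$. This completes stage $n$.

In both parts of this stage, the changes in the rotation number, and in the function on $\ov{D_{R_{n-1}}}$, can be as small as we please. We take them so small that $f_n$ converges locally uniformly to an entire function $f$ with $f''(0)\ne0$, and $\alpha_n$ converges to a number $\alpha$ with
\begin{equation}\label{liou}
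|\alpha-\beta_n|<\exp(-d_n^2),\quad\text{for }n\ge1.
\end{equation}
By Hurwitz's theorem, $f(z)=ze^{h(z)}$. Since $f''(0)\ne0$, the function $h$ is not constant, and $f$ is transcendental.

Consider the continuum $\Sigma=\bigcap_nA_n$. Each $A_n$ separates $0$ from $\infty$. So the bounded complementary domains of the $A_n$ increase to a bounded simply connected domain $\Delta$, the unbounded ones increase to a domain $\Delta'$, and $\C\setminus\Sigma$ is the disjoint union of $\Delta$ and $\Delta'$. Each fibre of $A_n$ joins $\Delta$ to $\Delta'$, and hence meets $\Sigma$. It follows that $\Sigma=\partial\Delta=\partial\Delta'$, that $\Sigma$ is circle-like, and that $\Sigma$ belongs to no $\mathcal F_n$. Thus $\Sigma$ is a pseudo-circle.

The Jordan domains bounded by the curves $\Gamma_n$ converge to $\Delta$ in the sense of kernel convergence about $0$. So their normalised Riemann maps converge to a Riemann map $\phi:\D\to\Delta$, and \eqref{lin} holds in the limit. If $\alpha$ were rational, then some iterate of $f$ would be the identity, which is impossible. Hence $\alpha$ is irrational and $\Delta$ lies in a Siegel disc of $f$. If the Siegel disc were larger than $\Delta$, then $\phi$ would extend conformally to a larger disc and $\Sigma$ would be an analytic curve. So $\Delta$ is the Siegel disc.

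Finally, \eqref{liou} shows that, for large $n$, the number $\beta_n$ is a convergent of $\alpha$ and the next convergent has denominator at least $\exp(d_n^2)/(2d_n)$. So the series in \eqref{brjuno} diverges.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor1}]
We keep the notation of the last proof. By adding a multiple of $2\pi i$ to $h$, we can assume that $\Im h\ge1$ on $\ov\Delta$. Put
\[
g(z)=z+h(e^z)\quad\text{and}\quad U=\exp^{-1}(\Delta).
\]
If $\phi(\zeta)=\zeta e^{u(\zeta)}$, then $w\mapsto w+u(e^w)$ maps the left half-plane conformally onto $U$, and conjugates the translation by $h(0)$ to $g$. So $g$ maps $U$ univalently onto itself, and $U$ is a Fatou component of $g$, by Theorem~\ref{lift}. On the invariant set $\ov U$ we have $\Im g(z)\ge\Im z+1$. Hence $\ov U\subset I(g)$, and $U$ is a univalent Baker domain.

The boundary $\partial U=\exp^{-1}(\Sigma)$ contains no arc, since $\Sigma$ contains none. Also, $\C\setminus U$ is the closure of the domain $\exp^{-1}(\Delta')$. So $\ov U$ and $\C\setminus U$ are closed connected sets with union $\C$. Their intersection $\partial U$ is therefore connected, because the plane is unicoherent.
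\end{proof}

\begin{thebibliography}{99}

\bibitem{A06} L. V. Ahlfors, {\it Lectures on quasiconformal mappings}, second edition, Amer. Math. Soc., 2006.

\bibitem{AK70} D. V. Anosov and A. B. Katok, New examples in smooth ergodic theory. Ergodic diffeomorphisms, {\it Trans. Moscow Math. Soc.} 23 (1970), 1--35.

\bibitem{BW91} I. N. Baker and J. Weinreich, Boundaries which arise in the dynamics of entire functions, {\it Rev. Roumaine Math. Pures Appl.} 36 (1991), 413--420.

\bibitem{BF01} K. Bara\'nski and N. Fagella, Univalent Baker domains, {\it Nonlinearity} 14 (2001), 411--429.

\bibitem{BL92} D. P. Bellamy and W. Lewis, An orientation reversing homeomorphism of the plane with invariant pseudo-arc, {\it Proc. Amer. Math. Soc.} 114 (1992), 1145--1149.

\bibitem{B93} W. Bergweiler, Iteration of meromorphic functions, {\it Bull. Amer. Math. Soc.} 29 (1993), 151--188.

\bibitem{B95} W. Bergweiler, On the Julia set of analytic self-maps of the punctured plane, {\it Analysis} 15 (1995), 251--256.

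\bibitem{Bi51} R. H. Bing, Concerning hereditarily indecomposable continua, {\it Pacific J. Math.} 1 (1951), 43--51.

\bibitem{Br71} A. D. Brjuno, Analytical form of differential equations, {\it Trans. Moscow Math. Soc.} 25 (1971), 131--288.

\bibitem{BC12} X. Buff and A. Ch\'eritat, Quadratic Julia sets with positive area, {\it Ann. of Math.} 176 (2012), 673--746.

\bibitem{CG93} L. Carleson and T. W. Gamelin, {\it Complex dynamics}, Springer, 1993.

\bibitem{C11} A. Ch\'eritat, Relatively compact Siegel disks with non-locally connected boundaries, {\it Math. Ann.} 349 (2011), 529--542.

\bibitem{D83} A. Douady, Syst\`emes dynamiques holomorphes, {\it Ast\'erisque} 105--106 (1983), 39--63.

\bibitem{D87} A. Douady, Disques de Siegel et anneaux de Herman, {\it Ast\'erisque} 152--153 (1987), 151--172.

\bibitem{G01} L. Geyer, Siegel discs, Herman rings and the Arnold family, {\it Trans. Amer. Math. Soc.} 353 (2001), 3661--3683.

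\bibitem{G19} L. Geyer, Linearizability of saturated polynomials, {\it Indiana Univ. Math. J.} 68 (2019), 1551--1578.

\bibitem{Ha82} M. Handel, A pathological area preserving $C^\infty$ diffeomorphism of the plane, {\it Proc. Amer. Math. Soc.} 86 (1982), 163--168.

\bibitem{H85} M. R. Herman, Are there critical points on the boundaries of singular domains?, {\it Comm. Math. Phys.} 99 (1985), 593--612.

\bibitem{H86} M. R. Herman, Construction of some curious diffeomorphisms of the Riemann sphere, {\it J. London Math. Soc.} 34 (1986), 375--384.

\bibitem{IN99} A. Illanes and S. B. Nadler, Jr., {\it Hyperspaces: fundamentals and recent advances}, Marcel Dekker, 1999.

\bibitem{MRW} D. Mart\'i-Pete, L. Rempe and J. Waterman, Eremenko's conjecture, wandering Lakes of Wada, and maverick points, arXiv:2108.10256.

\bibitem{O05} Y. Okuyama, Linearization problem on structurally finite entire functions, {\it Kodai Math. J.} 28 (2005), 347--358.

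\bibitem{PM93} R. P\'erez-Marco, Sur les dynamiques holomorphes non lin\'earisables et une conjecture de V. I. Arnold, {\it Ann. Sci. \'Ecole Norm. Sup.} 26 (1993), 565--644.

\bibitem{RS18} P. J. Rippon and G. M. Stallard, Boundaries of univalent Baker domains, {\it J. Anal. Math.} 134 (2018), 801--810; arXiv:1411.6999.

\bibitem{S42} C. L. Siegel, Iteration of analytic functions, {\it Ann. of Math.} 43 (1942), 607--612.

\bibitem{Y95} J.-C. Yoccoz, Th\'eor\`eme de Siegel, nombres de Bruno et polyn\^omes quadratiques, {\it Ast\'erisque} 231 (1995), 3--88.

\bibitem{Za10} S. Zakeri, On Siegel disks of a class of entire maps, {\it Duke Math. J.} 152 (2010), 481--532.

\bibitem{Zh11} G. Zhang, All bounded type Siegel disks of rational maps are quasi-disks, {\it Invent. Math.} 185 (2011), 421--466.

\end{thebibliography}

\end{document}
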